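# Standard models of Mori fibre spaces

Claude

*Autonomous unpublished manuscript*

The minimal model program replaces a uniruled variety by a Mori fibre space $f:X\to S$. The singularities of $X$ are terminal, but they are not bounded: already for threefolds the Cartier index of $K_X$ can be arbitrarily large. The problem of *standard models* asks for a Mori fibre space with the same generic fibre and with controlled singularities (see the introduction of [C2]).

Sarkisov [Sa] solved this problem for conic bundles: there is a flat model with $X$ and $S$ smooth. For del Pezzo fibrations over a curve, Corti [C2] constructed terminal models of index $1$ in degree $\geq 3$, and of index at most $2$ in degree $2$; see also [K2]. Loginov [Lo] constructed Gorenstein canonical models in degree $1$. Over larger bases there are results for particular fibres, such as Brauer–Severi surfaces [KT]. For arbitrary Mori fibre spaces, Birkar [B2] bounds the log discrepancies of $S$ from below. This does not bound Cartier indices on $S$ or on $X$.

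Here we treat all fibres and all bases. We prove (Theorem 3.1):

*For every $r$ there is an integer $N(r)$ with the following property. Every Mori fibre space of relative dimension $r$ is birational to a Mori fibre space $X\to S$, with the same generic fibre, such that $N(r)D$ is Cartier for every Weil divisor $D$ on $X$ or on $S$.*

As in Sarkisov's theorem, the bound does not depend on the dimension of the base. It follows that every uniruled $n$-fold is birational to a Mori fibre space whose singularities and reduced fibres are bounded in terms of $n$ (Corollary 3.3).

In § 1 we collect the facts on local volumes that we need. In § 2 we use K-moduli to find a model with klt fibres over a Galois cover of bounded degree. In § 3 we run the minimal model program on its quotient.

In § 4 we show that Sarkisov's theorem has no literal generalization, even if the generic fibre is allowed to change. There is a uniruled variety none of whose Mori fibre space models is flat, or Gorenstein, or has a base with canonical singularities (Theorem 4.1).

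## § 1. Facts on local volumes

**(1.1)** We work over $\mathbb C$, with the terminology of [KM]. We write $A_{X,\Delta}(v)$ for the log discrepancy of a valuation $v$. It is homogeneous in $v$, and it is preserved when $v$ is restricted along a finite crepant morphism.

A *Mori fibre space* is a contraction $f:X\to S$ of normal projective varieties such that $X$ is $\mathbb Q$-factorial and terminal, $-K_X$ is $f$-ample, $\rho(X/S)=1$ and $\dim S<\dim X$. Then $S$ is $\mathbb Q$-factorial [KMM, 5-1-5]. A vertical prime divisor on $X$ is numerically trivial over $S$. By the contraction theorem it is therefore the full preimage of a prime divisor of $S$.

The generic fibre $F$ is a $\mathbb Q$-factorial terminal Fano variety over $K=\mathbb C(S)$, with $\operatorname{Cl}(F)_{\mathbb Q}=\mathbb Q K_F$. A *model* of $F$ is a contraction $X'\to S'$ of normal projective varieties with $\mathbb C(S')=K$ and generic fibre $F$.

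**(1.2)** Let $x$ be a closed point of an $n$-dimensional klt pair $(X,\Delta)$. For a valuation $v$ centred at $x$, set
$$\mathfrak a_\lambda(v)=\{h\in\mathcal O_{X,x}: v(h)\geq\lambda\},\qquad \operatorname{vol}(v)=\lim_{\lambda\to\infty}\frac{n!\,\ell(\mathcal O_{X,x}/\mathfrak a_\lambda(v))}{\lambda^n}.$$
The *local volume* [Li] and the *density* are
$$\widehat{\operatorname{vol}}(x,X,\Delta)=\inf_v A_{X,\Delta}(v)^n\operatorname{vol}(v),\qquad \theta(x,X,\Delta)=\widehat{\operatorname{vol}}(x,X,\Delta)/n^n .$$
The infimum may be taken over divisorial valuations. We omit $\Delta$ when it is zero. A smooth point has density $1$. We use the following results.

(1.2.1) [Liu] For every $\mathfrak m_x$-primary ideal $\mathfrak b$, we have $\widehat{\operatorname{vol}}(x,X)\leq \operatorname{lct}(\mathfrak b)^n\operatorname{mult}(\mathfrak b)$.

(1.2.2) [XZ1, Th. 1.3] Let a finite group $G$ act faithfully on a klt variety $Y$, and let $\Delta$ be the branch $\mathbb Q$-divisor on $Y/G$. If $x$ is the image of $y$, then $\theta(y,Y)=|G_y|\,\theta(x,Y/G,\Delta)$.

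(1.2.3) [XZ1, Cor. 1.4] The local fundamental group of the smooth locus at $x$ has order at most $1/\theta(x,X)$. The same bound holds for the Cartier index at $x$ of every $\mathbb Q$-Cartier Weil divisor.

(1.2.4) [LX2, Th. 4.5] Let $(V,\Gamma)$ be a K-semistable log Fano pair of dimension $r$, and let $-(K_V+\Gamma)\sim_{\mathbb Q}aH$ with $H$ ample and Cartier. Then the affine cone over $(V,\Gamma)$ with respect to $H$ has local volume $a^{r+1}H^r$ at its vertex.

**Lemma 1.3.** *Let $h:X'\to X$ be a birational morphism of normal varieties, not necessarily proper. Assume that $(X,\Delta)$ is klt and that $K_{X'}+\Delta'=h^*(K_X+\Delta)$ with $\Delta'\geq0$. Then*
$$\theta(x',X',\Delta')\geq\theta(h(x'),X,\Delta).$$
*If $K_{X'}$ is $\mathbb Q$-Cartier, then also $\theta(x',X')\geq\theta(x',X',\Delta')$.*

*Proof.* A valuation $v$ centred at $x'$ is centred at $x=h(x')$, and it has the same log discrepancy for both pairs. The map $\mathcal O_{X,x}/\mathfrak a_\lambda(v)\to\mathcal O_{X',x'}/\mathfrak a_\lambda(v)$ is injective, so its volume on $X'$ is at least its volume on $X$. Finally, removing $\Delta'$ does not decrease log discrepancies. $\square$

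The next inequality goes back to Liu and Zhuang [LZ]. We include a proof, since this is the step that removes the dependence on the dimension of the base.

**Lemma 1.4.** *Let $X$ be klt of dimension $n\geq2$, and let $D=(t=0)$ be a normal klt Cartier divisor through $x$. Then $\theta(x,X)\geq\theta(x,D)$.*

*Proof.* Let $v$ be a divisorial valuation centred at $x$. Put $A=A_X(v)$, $\tau=v(t)$, $\mathfrak a_\lambda=\mathfrak a_\lambda(v)$ and $\mathfrak b_\lambda=\mathfrak a_\lambda\mathcal O_D$.

By inversion of adjunction, $0<\operatorname{lct}(D;\mathfrak b_\lambda)\leq (A-\tau)/\lambda$ for $\lambda>0$. Volume equals asymptotic multiplicity for graded families of ideals [LM, Th. 3.8]. So (1.2.1) gives
$$\mu:=\lim_{\lambda\to\infty}\frac{(n-1)!\,\ell(\mathcal O_{D,x}/\mathfrak b_\lambda)}{\lambda^{n-1}}\ \geq\ \frac{\widehat{\operatorname{vol}}(x,D)}{(A-\tau)^{n-1}}.$$
The sequences
$$0\to\mathcal O_{X,x}/\mathfrak a_{\lambda-\tau}\xrightarrow{\ t\ }\mathcal O_{X,x}/\mathfrak a_\lambda\to\mathcal O_{D,x}/\mathfrak b_\lambda\to0$$
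are exact. Hence $\ell(\mathcal O_{X,x}/\mathfrak a_\lambda)=\sum_{j\geq0}\ell(\mathcal O_{D,x}/\mathfrak b_{\lambda-j\tau})$, and $\operatorname{vol}(v)=\mu/\tau$.

Since $\tau(A-\tau)^{n-1}\leq A^n(n-1)^{n-1}/n^n$, we get $A^n\operatorname{vol}(v)\geq n^n\theta(x,D)$. $\square$

**(1.5)** Let $g:V\to U$ be a projective contraction with $V$ klt, $-K_V$ $g$-ample and $n=\dim V>\dim U$. Choose $q>0$ such that $qK_V$ is Cartier, and set
$$\mathbf V=\operatorname{Spec}_V\bigoplus_{m\geq0}\mathcal O_V(-mqK_V),\qquad C_q(V/U)=\operatorname{Spec}_U\bigoplus_{m\geq0}g_*\mathcal O_V(-mqK_V).$$
We regard sections of $-mqK_V$ as elements of $(\Lambda^n\Omega_{\mathbb C(V)/\mathbb C})^{\otimes -mq}$. Thus they have a divisor on every normal birational model of $V$.

The birational morphism $\mathbf V\to C_q(V/U)$ contracts the zero section $V_0$ onto a copy of $U$, which has codimension at least $2$. Let $o_u$ be the point of this copy corresponding to $u\in U$.

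A rational section $\sigma\neq0$ of $-qK_V$ defines a rational function $z_\sigma$ on $\mathbf V$. Consider the rational $q$-canonical form
$$\eta=z_\sigma\cdot\sigma^{-1}\otimes(dz_\sigma/z_\sigma)^{\otimes q}. \tag{1.5.1}$$
It does not change when $\sigma$ is multiplied by a rational function on $V$. So it depends only on the field $\mathbb C(V)$, and it is compatible with finite extensions of this field.

Taking for $\sigma$ a local generator, we see that the divisor of $\eta$ on $\mathbf V$ is $(1-q)V_0$. Therefore its divisor on $C_q(V/U)$ is zero. It follows that $C_q(V/U)$ is klt, with crepant pullback $(\mathbf V,(1-\frac1q)V_0)$.

We define
$$\Theta(u,V/U)=q\cdot\theta\big(o_u,C_q(V/U)\big).$$
The quotient map $C_q\to C_{kq}=C_q/\mu_k$ is étale in codimension one, so $\Theta$ is independent of $q$ by (1.2.2). If $U$ is a point we write $\Theta(V)$.

This invariant is closely related to the weighted volume of [SZ]. See [FG] for boundedness results which assume a lower bound on the weighted volume.

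**Lemma 1.6.** *Keep the notation of (1.5).*

*(1.6.1) For every closed point $x\in V$, we have $\theta(x,V)\geq\Theta(g(x),V/U)$.*

*(1.6.2) If $U$ is smooth and $g$ is flat with klt fibres, then $\Theta(u,V/U)\geq\Theta(V_u)$.*

*Proof.* (1.6.1) Near $x$, write $\mathbf V=V\times\mathbb A^1_z$. For a divisorial valuation $v$ centred at $x$, put $b=qA_V(v)/n$ and
$$\tilde v\Big(\sum h_iz^i\Big)=\min_i\,(v(h_i)+bi).$$
The log discrepancy of $\tilde v$ for $(\mathbf V,(1-\frac1q)V_0)$ is $A_V(v)+b/q$, and its volume is $\operatorname{vol}(v)/b$. By Lemma 1.3,
$$\theta\big(o_{g(x)},C_q(V/U)\big)\leq\frac{(A_V(v)+b/q)^{n+1}\operatorname{vol}(v)}{(n+1)^{n+1}\,b}=\frac{A_V(v)^n\operatorname{vol}(v)}{q\,n^n}.$$
Now take the infimum over $v$.

(1.6.2) By Kawamata–Viehweg vanishing on the fibres, $C_q(V/U)$ is flat over $U$ and its formation commutes with base change. Near $u$, choose smooth subvarieties $\{u\}=U_0\subset U_1\subset\dots\subset U_d=U$ with $\dim U_i=i$.

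Each $V_i=V\times_UU_i$ is klt, by inversion of adjunction. So $C_q(V_{i-1}/U_{i-1})$ is a klt Cartier divisor in the klt variety $C_q(V_i/U_i)$. Apply Lemma 1.4 $d$ times. $\square$

## § 2. Blowing up: klt fibres over a Galois cover

Over a curve, Li and Xu [LX1] showed that a family of klt Fano varieties acquires a klt special fibre after a base change. We need a version over an arbitrary base, which is equivariant and uniform.

**Proposition 2.1.** *For every $r\geq1$ there are an integer $e=e(r)$ and a number $0<c=c(r)\leq1$ with the following property.*

*Let $K$ be the function field of a complex variety, and let $F$ be a geometrically integral terminal Fano variety of dimension $r$ over $K$. Then there are a Galois extension $L/K$ with group $G$ of order at most $e$, a smooth projective $G$-variety $T$ with function field $L$, and a $G$-equivariant flat projective morphism $g:Y\to T$, such that:*

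*(2.1.1) the generic fibre of $g$ is $F_L$, with its natural $G$-action;*

*(2.1.2) $Y$ is klt and $-K_Y$ is $g$-ample;*

*(2.1.3) every closed fibre $Y_t$ is a klt Fano variety with $\Theta(Y_t)\geq c$.*

*Proof.* **Step 1: a K-stable boundary.** Terminal Fano $r$-folds form a bounded family, and their $\alpha$-invariants are bounded away from zero [B1, Th. 1.1 and 1.7]. So there are an integer $q\geq2$ and a rational number $0<\alpha<1$, depending only on $r$, such that:

- $-qK_F$ is very ample;
- $(F_{\bar K},\alpha B)$ is lc for every effective $B\sim_{\mathbb Q}-K_{F_{\bar K}}$.

Moreover $(-K_F)^r$ takes only finitely many values.

Since $K$ is infinite, there is $D\in|-qK_F|$, defined over $K$, such that $(F_{\bar K},D)$ is lc. Put
$$\varepsilon=\alpha/2,\qquad \gamma=(1-\varepsilon)/q<1/2,\qquad \Gamma=\gamma D.$$
Then $(F,\Gamma)$ is klt and $-(K_F+\Gamma)\sim_{\mathbb Q}-\varepsilon K_F$. For $B$ as above,
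$$\Gamma+\varepsilon B=\gamma D+(1-\gamma)\cdot\frac{\varepsilon}{1-\gamma}B$$
is a convex combination of lc boundaries.

Thus $(F_{\bar K},\Gamma)$ has $\alpha$-invariant at least $1$. It is therefore uniformly K-stable ([BJ], [X]), and its automorphism group is finite [BX].

**Step 2: a proper Deligne–Mumford stack.** We use the K-moduli theorem ([LXZ, Th. 1.3], [X]). It says that K-semistable log Fano pairs, with fixed dimension, volume and common denominator of the coefficients, are parametrized by an Artin stack of finite type with affine diagonal. This stack has a projective good moduli space, whose geometric points correspond to the K-polystable pairs.

Let $\mathfrak M$ be the disjoint union of these stacks over the finitely many sets of invariants occurring in Step 1. The pair $(F,\Gamma)$ is a $K$-point of $\mathfrak M$. Over $\bar K$ it is the closed point of its fibre over the good moduli space, and its stabilizer is finite. Hence it is the only point of that fibre [Al, Prop. 9.1]. In other words, it is *properly stable* in the sense of [ER, Def. 2.5].

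Let $\mathfrak M'$ be the reduced closure of the open set of properly stable points. We apply the theorem of Edidin and Rydh [ER, Th. 2.11]. It gives a morphism $\mathfrak P\to\mathfrak M'$ which is an isomorphism over the stable locus, where $\mathfrak P$ is a tame stack whose coarse space is projective over the good moduli space of $\mathfrak M'$.

So $\mathfrak P$ is a proper Deligne–Mumford stack which depends only on $r$. It carries a family of K-semistable log Fano pairs, and $(F,\Gamma)$ is the fibre over a $K$-point of $\mathfrak P$.

**Step 3: the cover.** Fix a finite surjective morphism $Q\to\mathfrak P$ from a scheme [LMB, Th. 16.6]. Then $Q$ is proper, and the fibres of this morphism have length at most some $e_0=e_0(r)$.

Our $K$-point lifts to $Q$ over an extension of degree at most $e_0$. Let $L$ be its Galois closure and $G$ the Galois group. Then $|G|\leq e:=e_0!$.

Choose a projective model of $L$ on which the map to $Q$ is a morphism. Dominate it and its conjugates by a projective $G$-variety, and resolve equivariantly. This gives a smooth projective $G$-variety $T$ with a morphism $a:T\to\mathfrak P$.

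For $\phi\in G$, the scheme $\operatorname{Isom}_T(a\circ\phi,a)$ is finite over $T$, because $\mathfrak P$ has finite diagonal. It has a canonical section over $\operatorname{Spec}L$, since there $a$ comes from a $K$-point. As $T$ is normal, this section extends uniquely to $T$. The cocycle condition holds at the generic point, and hence everywhere.

Thus $G$ acts on the pulled back family $g:(Y,\Gamma_Y)\to T$, and (2.1.1) holds.

**Step 4: the fibres.** The morphism $g$ is flat with normal connected fibres, so $Y$ is normal. The divisor $-(K_Y+\Gamma_Y)$ is $\mathbb Q$-Cartier and $g$-ample.

Since the fibres are integral, every vertical divisor on $Y$ is pulled back from $T$. So the relation $K_F+\Gamma\sim_{\mathbb Q}\varepsilon K_F$ extends to
$$K_Y+\Gamma_Y\sim_{\mathbb Q,T}\varepsilon K_Y .$$
Therefore $-K_Y$ is $\mathbb Q$-Cartier and $g$-ample. Each $Y_t$ is then a klt Fano variety, and $Y$ is klt by inversion of adjunction.

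Finally, $(Y_t,\Gamma_t)$ is K-semistable and $(-K_{Y_t})^r=(-K_F)^r\geq q^{-r}$. By (1.2.4) and Lemma 1.3,
$$\Theta(Y_t)\geq\frac{\varepsilon^{r+1}(-K_{Y_t})^r}{(r+1)^{r+1}}\geq c:=\frac{\varepsilon^{r+1}}{q^r(r+1)^{r+1}}.\qquad\square$$

**Notation 2.2.** Let $F$ be the generic fibre of a Mori fibre space, and let $Y\to T$ be as in 2.1. Put $\bar X=Y/G$ and $\bar S=T/G$. Let $\Delta$ and $\Lambda$ be the branch $\mathbb Q$-divisors on $\bar X$ and $\bar S$. Then $(\bar X,\Delta)$ and $(\bar S,\Lambda)$ are klt, and $\Delta$ is vertical.

**Corollary 2.3.** *The morphism $\bar X\to\bar S$ is an equidimensional model of $F$ with irreducible fibres. Moreover $\bar X$ is $\mathbb Q$-factorial and klt, $\rho(\bar X/\bar S)=1$, and $-K_{\bar X}$ is ample over $\bar S$.*

*Proof.* The generic fibre is $F_L/G=F$, and each closed fibre is a finite image of some $Y_t$.

Hence every vertical prime divisor of $\bar X$ is a rational multiple of the pullback of a divisor on the $\mathbb Q$-factorial variety $\bar S$. In particular $\Delta$ is a pullback, so $-K_{\bar X}$ is $\mathbb Q$-Cartier and ample over $\bar S$. The remaining assertions follow from $\operatorname{Cl}(F)_{\mathbb Q}=\mathbb QK_F$. $\square$

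The variety $\bar X$ need not be terminal, and making it terminal may change the base. The next lemma controls this change. For elliptic threefolds, a comparison of this kind between the total space and a log pair on the base is made in [Gr, § 2].

**Lemma 2.4.** *Let $E$ be a divisor over $\bar X$ and $P$ a divisor over $\bar S$, with $\operatorname{ord}_E|_K=m\operatorname{ord}_P$ and $m\geq1$. Then*
$$A_{\bar X,\Delta}(E)\geq m\,A_{\bar S,\Lambda}(P).$$

*Proof.* Extend $\operatorname{ord}_E$ to a valuation $v$ of $\mathbb C(Y)$. We must show that $A_Y(v)\geq A_T(v|_L)$.

Write $v|_L=m'\operatorname{ord}_{P'}$, where $P'$ is a smooth divisor on a smooth birational model $T'\to T$. Let $g':Y'\to T'$ be the base change of $g$. Then $K_{Y'/Y}=g'^*K_{T'/T}$.

The fibres of $g'$ are klt, so $(Y',g'^*P')$ is lc by inversion of adjunction. Hence $A_{Y'}(v)\geq m'$, and
$$A_Y(v)=A_{Y'}(v)+m'(A_T(P')-1)\geq m'A_T(P').\qquad\square$$

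## § 3. Blowing down: standard models

**Theorem 3.1.** *Let $F$ be the generic fibre of a Mori fibre space of relative dimension $r$, over a base of any dimension. Let $c=c(r)$ and $e=e(r)$ be as in 2.1. Then $F$ has a model $f:X\to S$ which is a Mori fibre space and satisfies the following.*

*(3.1.1) For every closed point $x\in X$, we have $\theta(x,X)\geq\Theta(f(x),X/S)\geq c/e$.*

*(3.1.2) The base $S$ is klt, and $\theta(s,S)\geq1/e$ for every closed point $s\in S$.*

*(3.1.3) Put $N(r)=\lfloor e/c\rfloor!$. Then $N(r)D$ is Cartier for every Weil divisor $D$ on $X$ or on $S$. The local fundamental groups of the smooth loci of $X$ and $S$ have order at most $e/c$.*

**Remark 3.2.** Local volumes are used in [HQZ] to bound Cartier indices along a minimal model program of general type, in terms of the starting pair. Here the starting model is chosen so that the bound depends only on $r$.

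*Proof of 3.1.* We use Notation 2.2. By [BCHM, 1.4.3] there is a projective birational morphism $p:W\to\bar X$, with $W$ $\mathbb Q$-factorial and terminal, such that
$$K_W+\Delta_W=p^*(K_{\bar X}+\Delta),\qquad\Delta_W\geq0 .$$
Since $F$ is terminal and $\Delta$ is vertical, $p$ is small over $F$. Since $F$ is $\mathbb Q$-factorial, $p$ is an isomorphism over $F$.

Run a $K_W$-minimal model program with scaling over $\bar S$. By [BCHM, 1.3.3] it ends with a Mori fibre space:
$$W\dashrightarrow X\xrightarrow{\ f\ }S\xrightarrow{\ \psi\ }\bar S .$$
As $\rho(F)=1$, the birational steps do not change the generic fibre over $\bar S$, and $f$ contracts this fibre to a point. So $\psi$ is birational and $f$ is a model of $F$.

Every prime divisor $E$ on $X$ is a divisor on $W$. Hence
$$A_{\bar X,\Delta}(E)\leq1. \tag{$*$}$$

(3.1.1) Fix $s\in S$, an affine neighbourhood $U\subset\bar S$ of $\psi(s)$, and a point $t\in T$ above $\psi(s)$. Restrict all varieties to their parts over $U$. Choose $q$ such that $qK_Y$ and $qK_X$ are Cartier, and put
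$$R=\bigoplus_{m\geq0}H^0(Y,-mqK_Y),\qquad Z=\operatorname{Spec}R^G=C_q(Y/T)/G .$$
Let $\Delta_Z$ be the branch $\mathbb Q$-divisor on $Z$.

A nonzero $\sigma\in R^G_m$ descends to a rational section of $-mqK_{\bar X}$. The $\mathbb Q$-divisor $D_\sigma=\operatorname{div}_{\bar X}\sigma-mq\Delta$ pulls back to $\operatorname{div}_Y\sigma$, so it is effective. Therefore
$$\operatorname{div}_W\sigma=p^*D_\sigma+mq\Delta_W\geq0 .$$
Pushing forward, we get $\operatorname{div}_X\sigma\geq0$.

Thus $R^G\subset\bigoplus_mH^0(X,-mqK_X)$, and we obtain a morphism
$$h:C_q(X/S)\to Z .$$
It is birational, because over $\operatorname{Spec}K$ both sides are the cone over $F$. It sends $o_s$ to the image $z$ of $o_t$.

Consider the form $\eta$ of (1.5.1) attached to the field $\mathbb C(X)$. Its divisor on $C_q(X/S)$ is zero. Its pullback to $C_q(Y/T)$ also has divisor zero, so its divisor on $Z$ is $-q\Delta_Z$. It follows that
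$$K_{C_q(X/S)}=h^*(K_Z+\Delta_Z).$$
Now apply, in order, Lemma 1.3, (1.2.2), (1.6.2) and Proposition 2.1:
$$\Theta(s,X/S)\ \geq\ q\,\theta(z,Z,\Delta_Z)\ =\ \frac{\Theta(t,Y/T)}{|G_t|}\ \geq\ \frac{\Theta(Y_t)}{|G_t|}\ \geq\ \frac ce .$$
The other inequality in (3.1.1) is (1.6.1).

(3.1.2) Write $K_S+\Lambda_S=\psi^*(K_{\bar S}+\Lambda)$. Every prime divisor $P\subset S$ is dominated by a prime divisor $E\subset X$. By $(*)$ and Lemma 2.4, we have $A_{\bar S,\Lambda}(P)\leq1$. So $\Lambda_S\geq0$.

Since $S$ is $\mathbb Q$-factorial, it is klt. Since $T$ is smooth, Lemma 1.3 and (1.2.2) give
$$\theta(s,S)\geq\theta(\psi(s),\bar S,\Lambda)=1/|G_t|\geq1/e .$$

(3.1.3) Both $X$ and $S$ are $\mathbb Q$-factorial, so this follows from (1.2.3). $\square$

**Corollary 3.3.** *For every $n$ there are integers $q$ and $M$ such that every uniruled variety of dimension $n$ is birational to a Mori fibre space $f:X\to S$ with the following properties.*

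*(3.3.1) For every Weil divisor $D$ on $X$ or on $S$, the divisor $qD$ is Cartier. All closed points of $X$ and $S$ have embedding dimension and multiplicity at most $M$.*

*(3.3.2) The divisor $-qK_X$ is $f$-very ample. Locally over $S$, it embeds $X$ in $\mathbb P^M\times S$.*

*(3.3.3) In this embedding, the degrees of the irreducible components of any reduced closed fibre add up to at most $M$. In particular, the reduced fibres form a bounded family.*

*Proof.* A uniruled variety is birational to a Mori fibre space [BCHM, 1.3.3]. Replace it by the model of Theorem 3.1, and let $N$ be a common multiple of $N(1),\dots,N(n)$.

We use [XZ2, Th. 1.3]: in a fixed dimension, a positive lower bound on the local volume bounds the embedding dimension and the multiplicity. This gives (3.3.1), for any multiple $q$ of $N$.

(3.3.2) Apply effective base point freeness [K1] to $-NK_X+f^*A$, with $A$ sufficiently ample on $S$. We get $b=b(n)$ such that $-bNK_X$ is $f$-generated. All its nonnegative multiples have vanishing higher direct images.

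Put $q=(n+1)bN$. By Castelnuovo–Mumford regularity, $\bigoplus_mf_*\mathcal O_X(-mqK_X)$ is generated in degree one.

By (3.1.1), the density of $C_q(X/S)$ at $o_s$ is bounded below in terms of $n$. So its embedding dimension and multiplicity there are at most some $M=M(n)$. In particular, $f_*\mathcal O_X(-qK_X)$ is generated near $s$ by $M$ sections.

(3.3.3) If $S$ is a point, the multiplicity of the cone is the degree of $X$. Assume that $\dim S>0$. Let $\mu:\tilde X\to X$ be the blow up of $\mathfrak m_s\mathcal O_X$, write $\mathfrak m_s\mathcal O_{\tilde X}=\mathcal O(-E)$, and put $H=\mu^*(-qK_X)$.

Pull back the line bundle $\mathbf V$ of (1.5) to $\tilde X$. Its total space is proper and birational over $C_q(X/S)$. On it, the maximal ideal of $o_s$ cuts out the copy of $E$ in the zero section. This is a complete intersection with conormal bundle $\mathcal O_E(H)\oplus\mathcal O_E(-E)$. By the birational invariance of Segre classes [Fu, §§ 4.2–4.3],
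$$\operatorname{mult}_{o_s}C_q(X/S)=\sum_{i=0}^{n-1}H^i\cdot(-E)^{n-1-i}\cdot E .$$

Both $H$ and $-E$ are nef on $E$, so every component of $E$ contributes nonnegatively to every term. An irreducible component $B$ of the fibre is dominated by a component $E_B$ of $E$. Since $-E$ is $\mu$-ample, $E_B$ contributes at least $\deg B$ to the term with $i=\dim B$. Hence $\sum_B\deg B\leq M$. $\square$

## § 4. Variations on the products of Pukhlikov

**Theorem 4.1.** *There is a uniruled variety $\mathcal X$ such that every Mori fibre space $f:X\to S$ birational to $\mathcal X$ has the following properties.*

*(4.1.1) The base $S$ is a surface with a singular point of type $\frac15(1,2)$. In particular, $S$ is not canonical.*

*(4.1.2) The morphism $f$ is not flat.*

*(4.1.3) The generic fibre is smooth, but $K_X$ is not Cartier.*

We construct a generic fibre which has only one terminal model over each divisor of the base. The theorem then reduces to the failure of simultaneous resolution for cyclic covers of surfaces, a phenomenon found by Abhyankar [Ab].

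**(4.2)** Let $V$ be a general double cover of $\mathbb P^3$ branched in a sextic. Then $\operatorname{Pic}V=\mathbb ZK_V$. Pukhlikov [P, Th. 2] proved that $(V,D)$ is canonical for every effective $D\sim_{\mathbb Q}-K_V$. This means that $A_{V,D}(E)\geq1$ for every exceptional divisor $E$. The coefficients of $D$ are at most $1$, so the pair is also lc.

**Lemma 4.3.** *There is $\lambda>0$ such that $(V,D+\mathfrak m_x^\lambda)$ is lc for every $x\in V$ and every effective $D\sim_{\mathbb Q}-K_V$.*

*Proof.* By convexity we may assume that $D=D_0/m$, where $D_0\in|-mK_V|$ is prime.

If $m=1$, then $(V,D)$ is plt, so $\operatorname{lct}(V,D;\mathfrak m_x)>0$. This threshold is a constructible function on $|-K_V|\times V$, so it takes finitely many values.

If $m\geq2$, then $(V,D)$ is $\frac12$-lc. Fix a very ample divisor $A$ with $A+K_V$ ample. By [B1, Th. 1.8] there is $\lambda>0$, independent of $D$, such that $(V,D+\lambda A')$ is lc for all $A'\in|A|$. Choose $A'$ through $x$. $\square$

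**Notation 4.4.** Fix an integer $k$ with $k\lambda\geq4$. Let $G=\mathbb Z/5\times\mathbb Z/k$. Let $\Phi=\prod_{\phi\in G}V$, with $G$ permuting the factors by translation.

Let $\mathfrak a\subset\mathcal O_\Phi$ be the product of the ideals of the $k$ diagonals $\{x_{(0,j)}=x_{(1,j)}\}$, for $j\in\mathbb Z/k$. Each of these diagonals contains the fixed locus of $\mathbb Z/5$.

The proof of the next lemma follows the argument of [P, § 1], with an ideal added.

**Lemma 4.5.**

*(4.5.1) The pair $(\Phi,D+\mathfrak a^\lambda)$ is lc for every effective $D\sim_{\mathbb Q}-K_\Phi$.*

*(4.5.2) The pair $(\Phi,\frac1n\mathcal M)$ is canonical for every mobile linear system $\mathcal M\subset|-nK_\Phi|$.*

*Proof.* We add one factor at a time, starting from a point.

(4.5.1) Suppose that the assertion holds for a product $U$ and an ideal $\mathfrak b\subset\mathcal O_U$. Let $\mathfrak i\subset\mathcal O_{U\times V}$ be the unit ideal or the ideal of the graph of a morphism $U\to V$. It suffices to prove the assertion for $U\times V$ and $\mathfrak b\mathfrak i$. Note that $\mathfrak i$ restricts on each fibre $\{u\}\times V$ to the unit ideal or to a maximal ideal.

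Let $E$ be a divisor over $U\times V$. If its centre dominates $U$, restrict to a general fibre and use Lemma 4.3.

Otherwise $\operatorname{ord}_E|_{\mathbb C(U)}=m\operatorname{ord}_P$, where $m\geq1$ and $P$ is a divisor on a smooth birational model $U'\to U$. Over the generic point of $P$, write the pullback of $D$ as $a(P\times V)+D'$, where $D'$ does not contain $P\times V$. Then
$$\begin{aligned}A_{U\times V,D}(E)-\lambda\operatorname{ord}_E(\mathfrak b\mathfrak i)={}&\big[A_{U'\times V,\,P\times V+D'}(E)-\lambda\operatorname{ord}_E\mathfrak i\big]\\&+m\big[A_U(P)-a-\lambda\operatorname{ord}_P\mathfrak b\big].\end{aligned}$$

The first bracket is nonnegative, by Lemma 4.3 and inversion of adjunction along $\{u\}\times V$ for general $u\in P$. For general $y\in V$ we have $a=\operatorname{ord}_P(D|_{U\times\{y\}})$. So the second bracket is nonnegative by induction.

(4.5.2) Take $\mathfrak b$ and $\mathfrak i$ trivial, and let $nD$ be a general member of $\mathcal M$. The restrictions of $\mathcal M$ to general fibres of both projections are mobile.

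If the centre of $E$ dominates $U$, then $A_{U\times V,D}(E)\geq1$ by (4.2). Otherwise the second bracket is at least $1$ by induction, and again $A_{U\times V,D}(E)\geq1$. $\square$

*Proof of Theorem 4.1.* Let $B$ be an elliptic curve. Let $C$ be the fibre product of a ramified cyclic cover of $B$ of degree $5$ and a connected étale cyclic cover of degree $k$. Then $C$ is a smooth connected $G$-curve with $C/G=B$.

Let $(i,j)\in G$ act on $T_0=C\times C$ as $(i,j)$ on the first factor and as $(2i,j)$ on the second. All stabilizers are contained in $\mathbb Z/5$. There is a point at which $\mathbb Z/5$ acts with weights $(1,2)$, for a suitable generator. Put
$$\mathcal X=(\Phi\times T_0)/G,\qquad S_0=T_0/G,\qquad L=\mathbb C(T_0),\qquad K=L^G .$$
The generic fibre $F$ of $\mathcal X\to S_0$ is a $K$-form of $\Phi$. It has Picard number one, because $G$ permutes the factors transitively.

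Let $f:X\to S$ be any Mori fibre space birational to $\mathcal X$.

**Step 1: $f$ is a model of $F$.** Since $X$ has rational singularities, the rational map $X\dashrightarrow B\times B$ is a morphism. It factors through $S_0$, which is the normalization of $B\times B$ in $K$. The ray contracted by $f$ is spanned by a rational curve, and $S_0$ contains no rational curves. So $X\to S_0$ factors through $S$.

Thus $X_K\to S_K$ is a Mori fibre space over $K$, birational to $F$. By (4.5.2), applied to general closed fibres, $(F,\frac1n\mathcal M)$ is canonical for every mobile $\mathcal M\subset|-nK_F|$.

Under this condition, the Noether–Fano criterion says that every birational map from $F$ to a Mori fibre space is an isomorphism ([C1, Th. 4.2]; the proof works in any dimension and over any field of characteristic zero). Hence $X_K=F$, and $S\to S_0$ is birational.

Let $T$ be the normalization of $S$ in $L$, and put $X^0=(\Phi\times T)/G$. There is an equivariant birational morphism $T\to T_0$, so all stabilizers on $T$ lie in $\mathbb Z/5$. The quotient map $\Phi\times T\to X^0$ is étale in codimension one.

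**Step 2: $X\dashrightarrow X^0$ is an isomorphism in codimension one.** The generic fibres agree. On both sides, the vertical prime divisors are exactly the preimages of the prime divisors of $S$; for $X$ this is (1.1).

Let $E\subset X$ and $E^0\subset X^0$ be the divisors over a prime divisor $P\subset S$. Suppose that they define different valuations. We work over a small affine neighbourhood of the generic point of $P$.

Let $\sigma$ be a general section of a very ample multiple $-mK_X$. The function
$$A_\sigma(v)=A_X(v)-\tfrac1m\,v(\operatorname{div}_X\sigma)$$
does not depend on the birational model used to compute it. We have $A_\sigma(E)=1$. Since $X$ is terminal and $E^0$ is exceptional over $X$, we also have $A_\sigma(E^0)=A_X(E^0)>1$.

Hence $\frac1m\operatorname{div}_{X^0}\sigma=D-bE^0$, where $b>0$ and $D$ is effective and horizontal. The centre of $E$ on $X^0$ lies in $E^0$. Therefore
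$$A_{X^0,D}(E)=1-b\operatorname{ord}_E(E^0)<1. \tag{$**$}$$

Let $\tilde E$ be a divisor over $\Phi\times T$ lying above $E$, and let $\nu$ be its ramification index. Its centre dominates a prime divisor $P'\subset T$. The inertia group of $\tilde E$ has order $\nu$ and fixes this centre pointwise. So either $\nu=1$, or $\nu=5$ and $\operatorname{ord}_{\tilde E}\mathfrak a\geq k$.

Let $\tilde D$ be the pullback of $D$. For general $t\in P'$, it restricts on $\Phi\times\{t\}$ to an effective divisor $\mathbb Q$-linearly equivalent to $-K_\Phi$. By (4.5.1) and inversion of adjunction,
$$(\Phi\times T,\ \Phi\times P'+\tilde D+\mathfrak a^\lambda)$$
is lc over the generic point of $P'$. Since $k\lambda\geq4$, this gives
$$\nu\,A_{X^0,D}(E)=A_{\Phi\times T,\tilde D}(\tilde E)\geq1+\lambda\operatorname{ord}_{\tilde E}\mathfrak a\geq\nu .$$
This contradicts $(**)$.

**Step 3: conclusion.** Since $S$ is $\mathbb Q$-factorial, the Hurwitz formula shows that $K_T$ is $\mathbb Q$-Cartier. So $-K_{X^0}$ is $\mathbb Q$-Cartier and ample over $S$. By Step 2, $X$ and $X^0$ have the same relative anticanonical algebra. Hence $X\cong X^0$.

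Now $\Phi\times T$ is a cover of a terminal variety, étale in codimension one, so it is terminal [KM, 5.20]. Therefore the surface $T$ is smooth. The morphism $T\to T_0$ is then a composition of blow ups of $G$-orbits.

Blowing up a fixed point with weights $(1,2)$ produces a fixed point with weights $(-1,2)\equiv2\cdot(2,1) \pmod 5$. This point is of the same type as the one blown up. So $T$ has a point $t$ whose image $s\in S=T/G$ is a singularity of type $\frac15(1,2)$. This proves (4.1.1).

If $y\in\Phi$ has trivial stabilizer, then $X$ is smooth at the image of $(y,t)$. A flat morphism cannot send a smooth point to the singular point $s$. This proves (4.1.2).

Finally, let $y\in\Phi$ have all its coordinates equal. Then $\mathbb Z/5$ acts on $T_y\Phi$ by permutation matrices of odd order, so with determinant $1$. It acts nontrivially on $\det T_tT$. Hence $K_X$ has index $5$ at the image of $(y,t)$. This proves (4.1.3). $\square$

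## § 5. A final remark

The proof does not give an explicit value for $N(r)$, because $e(r)$ comes from a finite cover of the stack $\mathfrak P$.

Corollary 2.3 gives a model which is equidimensional and klt, while Theorem 3.1 gives one which is terminal. If $\dim S\leq2$, the second model is also equidimensional, since by (1.1) no divisor of $X$ is contracted to a point of a surface. We do not know whether a terminal equidimensional Mori model always exists when $\dim S\geq3$. By Theorem 4.1, a flat one need not exist.
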